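\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}
\usepackage[capitalize,nameinlink]{cleveref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\ENP}{\mathsf{E}^{\mathsf{NP}}}
\newcommand{\EXP}{\mathsf{EXP}}
\newcommand{\NEXP}{\mathsf{NEXP}}
\newcommand{\NTIME}{\mathsf{NTIME}}
\newcommand{\Ppoly}{\mathsf{P}/\mathrm{poly}}
\newcommand{\VP}{\mathsf{VP}}
\newcommand{\VNP}{\mathsf{VNP}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Per}{Per}
\newcommand{\problem}[1]{\textsl{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

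\begin{document}
\sloppy
\pagenumbering{roman}

\title{Compressed truth tables as a source of\\ unconditional arithmetic circuit lower bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Belova, Golovnev, Kulikov, Mihajlin, and Sharipov showed that SETH-hardness of Hamiltonian Path, or of any of a long list of other problems, forces one of two circuit lower bounds. Either $\ENP$ has no series-parallel circuits of linear size, or explicit polynomials of constant degree need arithmetic circuits of arbitrarily large polynomial size.

We prove an arithmetic lower bound that has no hypothesis and no Boolean alternative, for polynomials constructed with an $\NP$ oracle. Over the integers and over every finite field, and for every constant~$\Delta$, we construct in polynomial time with such an oracle $t$-variate polynomials of degree~$\Delta$ with $0/1$ coefficients that require circuits of size $t^{\Omega(\Delta)}$ for all large~$t$. We also obtain multilinear polynomials with coefficients in $\ENP$ that require size $2^{\Omega(t)}$. Both bounds are optimal up to the constant in the exponent, and the circuits are unrestricted. Earlier exponential bounds of this kind charged for the height of the constants and did not cover finite fields.

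As a consequence, either $\NEXP\not\subseteq\Ppoly$, or the $r\times r$ permanent requires circuits of size $2^{r^{\Omega(1)}}$ infinitely often, over the integers and over every finite field of odd characteristic.

The proof uses no fast identity test. It evaluates a Boolean circuit on a compressed form of its truth table and compresses again after every gate. Each compression can be checked in less time than it takes to write the truth table down, and a table that cannot be compressed is the hard polynomial.
\end{abstract}

\thispagestyle{empty}
\newpage
\setcounter{tocdepth}{2}
\tableofcontents
\newpage
\pagenumbering{arabic}

\section{Introduction}
In this paper, we prove unconditional arithmetic circuit lower bounds, optimal up to a constant factor in the exponent, for polynomials whose coefficients are computed with the help of an $\NP$ oracle.

\subsection{Background}
For constant $\Delta$, every polynomial of degree~$\Delta$ in $t$ variables has an arithmetic circuit of size $O(t^\Delta)$. Over a finite field, counting shows that almost all of them need size $t^{\Delta-o(1)}$. The difficulty is to find one such polynomial efficiently.

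\paragraph{Lower bounds from hardness proofs.}
Belova, Golovnev, Kulikov, Mihajlin, and Sharipov~\cite{BGKMS23} tied this task to the Strong Exponential Time Hypothesis (SETH). They call a constant-degree family \emph{explicit} if its list of coefficients can be produced in deterministic polynomial time. Their main result is the following.

\begin{theorem}[\cite{BGKMS23}]\label{thm:belova}
Suppose that, for some $\lambda>1$, one of the problems listed in~\cite{BGKMS23} is $\lambda^n$-SETH-hard (the list contains \problem{Hamiltonian Path}, \problem{Graph Coloring}, and \problem{Set Cover}), or one of the parameterized problems listed there is $\lambda^k$-SETH-hard. Then (B) or (A) is true:
\begin{itemize}
\item[(B)] some language in $\ENP$ has no series-parallel Boolean circuits of size $O(n)$;
\item[(A)] for each $\gamma>1$, some explicit constant-degree family over $\Z$ has no arithmetic circuits of size $O(t^\gamma)$.
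\end{itemize}
\end{theorem}

\paragraph{Recent developments.}
Much has changed in the last months. Preprints by OpenAI~\cite{Ope26a} and by Anthropic refute the Exponential Time Hypothesis. Together with~\cite{JMV15}, this gives a lower bound of $\Omega(n\sqrt{\log n})$ for $\ENP$ against general Boolean circuits (see~\cite{CGGM26}), and so establishes~(B). Further preprints~\cite{Cla26,Ope26b} separate $\VP$ from $\VNP$. The arithmetic lower bounds announced there reach $t^{\Omega(\log t/(\log\log t)^2)}$ (see the account in~\cite{Raz26}). They are super-polynomial, but far from exponential.

Exponential bounds are known when both the notion of explicitness and the circuit model are weakened. Building on an identity test of Chukhin, Gajulapalli, Golovnev, and Mihajlin~\cite{CGGM26}, Sheshadri~\cite{She26} proves such bounds, infinitely often, for polynomials obtained from the nondeterministic time hierarchy. In these bounds a circuit pays for the \emph{height} of its constants as well as for its gates. The reason is that the identity tests add up squares of coefficients. This requires short numbers, and it fails modulo a prime. Both papers leave the corresponding test over a finite field open. Thus the model of \cref{thm:belova}, in which integer constants are free, is not covered, and neither is any finite field.

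\begin{question}\label{q:main}
Can one construct, even with an $\NP$ oracle, polynomials of degree $\Delta$ that require unrestricted circuits of size $t^{\Omega(\Delta)}$ over $\Z$ or over a finite field?
\end{question}

\subsection{Our Contribution}
We answer \cref{q:main} affirmatively. Below, a \emph{finitely generated ring} is a nonzero commutative ring with identity that is generated by finitely many elements. Examples are $\Z$, every finite field, and the subring of $\mathbb C$ generated by any fixed finite set of numbers.

\begin{restatable}{theorem}{intromain}\label{thm:main}
There is an absolute constant $c>0$ with the following property. For every finitely generated ring~$R$ and every integer $\Delta\ge1$, there is a family $(P_t)$ of $t$-variate polynomials of degree at most~$\Delta$ with coefficients in $\{0,1\}$ such that
\begin{itemize}
\item all coefficients of $P_t$ can be computed in time $t^{O(\Delta)}$ with an $\NP$ oracle;
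\item for all large $t$, every arithmetic circuit over $R$ for $P_t$ has size $\Omega(t^{c\Delta})$.
\end{itemize}
\end{restatable}

Compared with \cref{thm:belova}, the hardness assumption is gone, the alternative~(B) is gone, and the exponent is linear in the degree. The price is the $\NP$ oracle, the same resource that (B) already uses. The same construction gives a truly exponential bound.

\begin{restatable}{theorem}{introexp}\label{thm:exp}
For every finitely generated ring $R$, there is a family of $t$-variate multilinear polynomials with coefficients in $\{0,1\}$, computable in time $2^{O(t)}$ with an $\NP$ oracle, that requires arithmetic circuits over $R$ of size $2^{\Omega(t)}$ for all large~$t$.
\end{restatable}

The oracle can be traded back for a Boolean alternative, which is now a super-polynomial bound for general circuits. We write $\Per_r$ for the permanent of an $r\times r$ matrix of variables.

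\begin{restatable}{theorem}{introalt}\label{thm:alt}
Let $R$ be $\Z$ or a finite field of odd characteristic.
\begin{enumerate}
\item Either $\ENP\not\subseteq\Ppoly$, or both of the following hold: the families of \cref{thm:main} can be computed in deterministic time $2^{(\log t)^{O(1)}}$; and, for some $\delta>0$ and all large~$r$, $\Per_r$ requires circuits over $R$ of size $2^{r^\delta}$.
\item Either $\NEXP\not\subseteq\Ppoly$, or, for some $\delta>0$ and infinitely many $r$, $\Per_r$ requires circuits over $R$ of size $2^{r^\delta}$.
\end{enumerate}
\end{restatable}

The bounds for the permanent in \cref{thm:alt} are far above those announced in~\cite{Cla26,Ope26b}, so these announcements do not decide either alternative. Our construction also yields the literal conclusion of \cref{thm:belova} without its premise, and with general circuits in~(B).

\begin{restatable}{corollary}{introrecover}\label{cor:recover}
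Either some language in $\ENP$ has no Boolean circuits of size $O(n)$, or statement~(A) of \cref{thm:belova} holds.
\end{restatable}

\Cref{cor:recover} also follows from the refutation of the Exponential Time Hypothesis. We include it only to show that our construction implies \cref{thm:belova}. None of our proofs relies on a result announced in 2026.

\paragraph{On the scope of the results.}
We do not obtain size $t^{\Omega(\Delta)}$ for a family computable in deterministic polynomial time, and we prove no unconditional Boolean lower bound. Circuits over $\mathbb Q$ or $\mathbb C$ whose constants are not drawn from one finitely generated subring are not covered. Our constant is $c=2^{-43}$, and we have not tried to optimize it.

\subsection{Proof Overview}
We describe the argument over $\F_2$, which implies the result over $\Z$. View the coefficients of a polynomial as a function $f\colon\Gamma^n\to\F_2$, where $\Gamma$ is an alphabet of constant size~$Q$. Let $k\ll\ell\ll n$ be two small constant fractions of~$n$.

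\paragraph{From circuits to simple functions.}
Call $f$ \emph{simple} if it is a sum of $Q^k$ products, where the factors of each product depend on disjoint sets of at most $k$ coordinates. Different products may use different partitions of the coordinates. By depth reduction, a small arithmetic circuit makes its coefficient function simple. So it suffices to find a function that is not simple. Simplicity of a given truth table is an $\NP$ property, and therefore we may test every table that we meet. Suppose that all of them turn out to be simple. We derive a nondeterministic tautology test that beats exhaustive search.

\paragraph{The obstacle.}
The natural plan is to guess a simple representation of the truth table of every gate of the given Boolean circuit, and to verify that the guesses are consistent. This asks for an identity test on $n$ coordinates in time well below $Q^n$, which is the open problem mentioned above. We arrange never to test an identity on all $n$ coordinates.

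\paragraph{Pair sums.}
We store the truth table of a gate in a looser form, as a sum of at most $Q^\ell$ products of \emph{two} functions, each of which ignores at least $4\ell$ coordinates. Terms that ignore the same coordinates are collected into expressions
\[
\sum_{i\in\Gamma^\ell}u(i,x_S)\,v(i,x_T)\,.
\]
The tables $u$ and $v$, with the summation index $i$ counted as part of their input, have only $Q^{n-3\ell}$ entries. We can afford to write them down. We can also afford to guess simple representations \emph{of these tables} and to check them entry by entry.

\paragraph{Multiplication.}
The product of two such expressions has four tables and $2\ell$ summation coordinates, and we must bring it back to two tables and $\ell$ coordinates. Replace each table by its simple representation. Every resulting term is a sum, over the $2\ell$ coordinates, of a product of many small factors. Color each factor red with probability $1/4$ and blue otherwise. A summation coordinate occurs in two factors, so with probability $5/8$ it sees only one color and can be summed out inside that color class. About $3\ell/4$ summation coordinates survive, which leaves room for the number of terms. A coordinate of $x$ occurs in at most four factors, so each color misses a constant fraction of these coordinates. The red and blue parts therefore form a pair sum with the \emph{original} parameters. Since nothing deteriorates, the operation can be repeated for every gate.

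\paragraph{Summary.}
As long as the tables are simple, we can evaluate a Boolean circuit on all inputs at once in nondeterministic time $O(Q^{n-\ell})$. This contradicts a constructive form of the nondeterministic time hierarchy theorem. An algorithm with an $\NP$ oracle finds an input on which the resulting speed-up fails, replays the computation, and outputs the first table that is not simple.

\subsection{Related Work}
The overall scheme is the algorithmic method of Williams~\cite{Wil13,Wil14}. Alman and Chen~\cite{AC19} used it to construct rigid matrices with an $\NP$ oracle, and Chen, Lyu, and Williams~\cite{CLW20} showed how to make it work for all large input lengths. Guessing an arithmetic circuit and then verifying it goes back to Kabanets and Impagliazzo~\cite{KI04}, who assume a derandomization of identity testing. The constant-degree version, with verification by direct expansion, is from~\cite{BGKMS23}. Belova et al.~\cite{BKMRRS24} use it to derive~(A) from the co-nondeterministic hardness of \problem{MAX-$k$-SAT}.

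The works closest to ours are~\cite{CGGM26} and~\cite{She26}. The former proves that either $\mathsf{NE}$ requires Boolean circuits of size $2^n/(2n)$, or the constant-free classes $\VP^0$ and $\VNP^0$ differ. Its results over finite fields assume a faster identity test. The latter contains the size-and-height bounds discussed above (Theorems~18.18 and~18.19), and a version of the second part of \cref{thm:alt} for a resource measure of rational circuits (Theorem~21.3). Both certify a Boolean circuit by testing identities between compressed arrays. We replace these tests by the multiplication procedure of \cref{lem:mult}, which is our main contribution and, to our knowledge, is new. It is what removes the dependence on heights and on the characteristic. We do not solve the identity testing problem left open in those papers.

Two ingredients of the procedure have precedents. Applying a compression hypothesis again to the factors of a decomposition resembles the bootstrapping in~\cite{AC19}, and refreshing a representation after each gate is reminiscent of Gentry's bootstrapping~\cite{Gen09}. Distributing small factors randomly between two sides is familiar from lower bounds for branching programs~\cite{BRS93,BJS01}. The depth reduction in \cref{sec:rank} is standard~\cite{VSBR83,NW97,AV08,Koi12,Tav15}.

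Finally, bounds of order $t^{\Omega(\Delta)}$ are known in two other settings. Raz~\cite{Raz26} proves them for explicit polynomials against \emph{non-commutative} circuits. Over finite fields, they follow from algorithms for range avoidance~\cite{CHR24,Li24} if the construction may use symmetric alternation, a resource not known to be replaceable by an $\NP$ oracle.

\subsection{Structure}
\Cref{sec:prelims} fixes notation and states the known results that we use. \Cref{sec:rank} defines simple functions and relates them to arithmetic circuits. \Cref{sec:main} states the lemma on tautology testing and derives the main theorems from it. \Cref{sec:coloring} proves a coloring lemma, which \cref{sec:evaluation} uses to build the tautology test. Two remaining proofs are in \cref{sec:apx}.

\section{Preliminaries}\label{sec:prelims}
We write $[n]=\{1,\dotsc,n\}$, and $[Y]\in\{0,1\}$ for the truth value of a predicate~$Y$. For a string $x$ and a set $S$ of coordinates, $x_S$ is the restriction of $x$ to~$S$. Running times refer to random access machines.

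\subsection{Boolean Circuits}
Boolean circuits have gates of fan-in two, and their size is the number of gates. A circuit is a \emph{tautology} if it outputs $1$ on every input. The next theorem is needed only for \cref{thm:alt}.

\begin{theorem}\label{thm:known}
The following statements hold.
\begin{enumerate}
\item \cite{BH92} If $\EXP^{\NP}\subseteq\Ppoly$, then $\EXP^{\NP}=\EXP$.
\item \cite{IKW02,Wil13} If $\NEXP\subseteq\Ppoly$, then for every exponential-time verifier there is a polynomial $p$ such that every input $z$ that has a witness also has a witness encoded by the truth table of a circuit of size $p(|z|)$.
\item \cite{Wil13} If, for every constant $e$, tautologies with $N$ inputs and at most $N^e$ gates can be recognized in nondeterministic time $2^N/N^{\omega(1)}$, then $\NEXP\not\subseteq\Ppoly$.
\end{enumerate}
\end{theorem}

\subsection{Arithmetic Circuits}
An arithmetic circuit over a ring $R$ has leaves labeled by variables or by arbitrary elements of~$R$, and addition and multiplication nodes of fan-in two. It computes a formal polynomial. Its size is the number of nodes. (Counting edges, as in~\cite{BGKMS23}, changes the size by at most a constant factor.) A \emph{projection} substitutes variables and constants for variables, and does not increase the size.

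A field that is finitely generated as a ring is finite. Hence a finitely generated ring $R$ maps onto a finite field, namely its quotient by a maximal ideal. Applying this map to the constants of a circuit shows that a lower bound over that field, for a polynomial with $0/1$ coefficients, also holds over~$R$. \emph{From now on, $\F$ is a fixed finite field.}

\begin{theorem}[\cite{Val79}; see {\cite[Chapter~2]{Bur00}}]\label{thm:valiant}
Let $\F$ have odd characteristic. There is a constant $a_0$ such that, if $g(y,u_1,\dotsc,u_e)$ has an arithmetic formula of size at most $E$, where $E\ge\max\{e,2\}$, then $\sum_{u\in\{0,1\}^e}g(y,u)$ is a projection of $\Per_r$ for every $r\ge E^{a_0}$.
\end{theorem}

\subsection{Nondeterministic Time}
We use the efficient Cook--Levin theorem of~\cite{Tou01,FLMV05}, as stated in~\cite{Wil14}: every language in nondeterministic linear time reduces to 3-CNF formulas of quasi-linear size, and any given clause can be computed in polylogarithmic time with random access to the input. Pad the input to length $m^K$, and implement each access to the $m$ actual input bits by a multiplexer. This gives the following form.

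\begin{theorem}\label{thm:cooklevin}
Let $K$ be a positive integer and $L\in\NTIME[m^K]$. For every $z\in\{0,1\}^m$ there is a 3-CNF formula $\varphi_z$ with $m^K(\log m)^{O(1)}$ variables and clauses that is satisfiable if and only if $z\in L$. A Boolean circuit $G_z$ that maps the index of a clause to that clause can be constructed from $z$ in time $O(m^2)$.
\end{theorem}

We also use the hierarchy theorem of Fortnow and Santhanam~\cite{FS16} in the constructive form due to Chen, Lyu, and Williams~\cite{CLW20}. For completeness, \cref{apx:refuter} gives the proof.

\begin{restatable}[\cite{FS16,CLW20}]{lemma}{refuter}\label{lem:refuter}
For every integer $K\ge2$ there is a language $L\in\NTIME[m^K]$ with the following property. For every nondeterministic algorithm $\mathcal M$ that runs in time $O(m^{K-1})$ and guesses at most $m/2$ bits, there is a polynomial-time algorithm with an $\NP$ oracle that, on input $1^m$ with $m$ large enough, outputs $z\in\{0,1\}^m$ such that $\mathcal M(z)\ne L(z)$.
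\end{restatable}

\subsection{Parameters}
We fix
\[
b=2^{44},\qquad \Gamma=\{0,1\}^b,\qquad Q=|\Gamma|=2^b,\qquad c=2^{-43}\,.
\]
An integer $n$ is \emph{admissible} if it is a positive multiple of $2^{20}$. For such $n$, put
\[
k=n/2^{20},\qquad \ell=512k=n/2^{11}\,.
\]
Then $4^n=Q^{cn}$ and $Q^k=2^{2^{24}n}$. In particular, one factor $Q^k$ absorbs any factor of the form $16^n n^{O(1)}$. Throughout, $n$ is admissible and sufficiently large, where the threshold may depend on~$\F$.

\section{Product Rank}\label{sec:rank}
In this section, we define a measure of functions that is small whenever the associated polynomial has a small circuit.

\begin{definition}
Let $U$ be a set of coordinates with $1\le|U|\le n$. A \emph{$k$-product} on $\Gamma^U$ is a function $\prod_{B\in\pi}g_B(x_B)$, where $\pi$ is a partition of $U$ into nonempty parts of size at most $k$, and $g_B\colon\Gamma^B\to\F$ are arbitrary functions. The \emph{product rank} $\rk(f)$ of $f\colon\Gamma^U\to\F$ is the least number of $k$-products that sum to~$f$. We call $f$ \emph{simple} if $\rk(f)\le Q^k$.
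\end{definition}

A \emph{description} of a simple function lists at most $Q^k$ such products, each by its partition and the tables of its factors. This takes $Q^{2k}n^{O(1)}$ bits, and we pad it to exactly $Q^{3k}$ bits. In time $Q^{3k}$, one can use a description of $f$ to evaluate $f$ at a point, or to build a Boolean circuit for $x\mapsto[f(x)=1]$. Given the table of $f$, the existence of a description is an $\NP$ question.

We record two immediate facts. First, fixing some of the coordinates turns a description of $f$ into a description of the restricted function. Second, $f=\sum_{\lambda\in\F}\lambda\cdot[f=\lambda]$ and $|\F|\le Q^{k/4}$, so that
\begin{equation}\label{eq:indicators}
\text{if }\rk([f=\lambda])\le Q^{3k/4}\text{ for all }\lambda\in\F,\text{ then $f$ is simple.}
\end{equation}

For $f\colon\Gamma^n\to\F$ and a partition $\Pi=(X_1,\dotsc,X_d)$ of $[n]$ into nonempty \emph{blocks}, define
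\[
P_{f,\Pi}=\sum_{x\in\Gamma^n}f(x)\prod_{j=1}^d y_{j,x_{X_j}}\,.
\]
This is a multilinear polynomial of degree at most $d$ in the variables $y_{j,a}$, where $j\in[d]$ and $a\in\Gamma^{X_j}$.

\begin{lemma}\label{lem:depth}
Suppose that all blocks of $\Pi$ have size at most $k/2$. If $P_{f,\Pi}$ has an arithmetic circuit over $\F$ of size at most $Q^{cn}$, then $\rk(f)\le Q^{3k/4}$.
\end{lemma}
\begin{proof}
A polynomial has \emph{type} $J\subseteq[d]$ if each of its monomials consists of one variable $y_{j,\cdot}$ for every $j\in J$ and of no other variables. The \emph{weight} of $J$ is $\sum_{j\in J}|X_j|$. A circuit is \emph{typed} if every node $u$ carries a set $J(u)\subseteq[d]$ subject to the following rules. A leaf $y_{j,a}$ carries $\{j\}$, a nonzero constant carries $\emptyset$, and the constant $0$ may carry any set. A sum node carries the same set as both of its children. A product node carries the disjoint union of the sets of its children. The polynomial $P_u$ computed at $u$ then has type $J(u)$.

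\paragraph{Making the circuit typed.}
Replace every node by $2^d$ nodes that compute its parts of each type~$J$. For a product node, the part of type $J$ is a sum of $2^{|J|}$ products of parts of the children. This uses at most $2\cdot3^d\le 2\cdot 4^n$ nodes per original node. Hence $P_{f,\Pi}$ has a typed circuit of size at most $\sigma_0=2Q^{2cn}$.

\paragraph{Splitting off one factor.}
Consider a typed circuit of size at most $\sigma$. Call a node \emph{heavy} if its set has weight more than $k/2$. Let $V$ be the set of heavy product nodes with no heavy child. The sets of these nodes have weight in $(k/2,k]$. For heavy $u$ and $v\in V$, define $H_{u,v}$ as follows.
\begin{itemize}
\item If $u$ is a leaf, then it is the constant $0$, and $H_{u,v}=0$.
\item If $u\in V$, then $H_{u,v}=[u=v]$.
\item If $u=u_1+u_2$, then $H_{u,v}=H_{u_1,v}+H_{u_2,v}$.
\item If $u=u_1\times u_2\notin V$, fix a heavy child, say $u_1$, and let $H_{u,v}=H_{u_1,v}P_{u_2}$.
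\end{itemize}
By induction, $P_u=\sum_{v\in V}P_vH_{u,v}$, and $H_{u,v}=0$ unless $J(v)\subseteq J(u)$. Fix $v$. For every heavy $u$ with $J(v)\subseteq J(u)$, the rules compute $H_{u,v}$ with one new node that carries $J(u)\setminus J(v)$. (In the last rule, this node is a zero leaf if $J(v)\not\subseteq J(u_1)$.) So these polynomials are computed in a typed circuit of size at most $2\sigma$.

\paragraph{Iterating.}
We claim the following for every $i\ge0$. If $u$ is a node in a typed circuit of size at most $\sigma$, and $J(u)$ is nonempty and has weight at most $(i+2)k/2$, then $P_u$ is a sum of at most $(2^i\sigma)^i$ products of polynomials whose types partition $J(u)$ and have weight at most~$k$. If the weight of $J(u)$ is at most $k$, one factor suffices, and this covers $i=0$. Otherwise write $P_u=\sum_vP_vH_{u,v}$. For each nonzero $H_{u,v}$, the set $J(u)\setminus J(v)$ is nonempty and has weight at most $(i+1)k/2$. Induction gives at most $\sigma(2^{i-1}\cdot2\sigma)^{i-1}\le(2^i\sigma)^i$ products.

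Apply the claim to the output node with $i=2n/k=2^{21}$. Since $2cn\cdot i=k/2$, we get $(2^i\sigma_0)^i=O(Q^{k/2})\le Q^{3k/4}$ products. The coefficient function of each of them is a $k$-product on $\Gamma^n$, and these functions sum to~$f$.
\end{proof}

\section{Main Results}\label{sec:main}
We first state the tautology test, whose proof occupies \cref{sec:coloring,sec:evaluation}. The test interacts with an untrusted helper. A \emph{request} is the table of a function $\Gamma^U\to\F$ with $1\le|U|\le n$. An \emph{answer} is a string of $Q^{3k}$ bits, and it is \emph{correct} if it is a description of the requested function.

\begin{restatable}{lemma}{verifier}\label{lem:verifier}
There is a deterministic algorithm $\mathcal V$ that, given a Boolean circuit $D$ with $bn$ inputs and at most $Q^{\ell/3}$ gates, makes a sequence of requests and has the following properties.
\begin{itemize}
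\item It rejects as soon as it gets an incorrect answer. Otherwise, the number of requests depends only on $n$ and $D$, and is at most $Q^{\ell-3k}$.
\item It accepts if and only if all answers are correct and $D$ is a tautology.
\item It runs in time $O(Q^{n-\ell})$.
\end{itemize}
\end{restatable}

Later requests may depend on earlier answers. The concatenation of all answers, which we call the \emph{transcript}, has at most $Q^\ell$ bits.

\subsection{Unconditional Lower Bounds}
\begin{theorem}\label{thm:hard}
There is an algorithm with an $\NP$ oracle that, for every large enough admissible~$n$, runs in time $Q^{O(n)}$ and outputs the table of a function $f_n\colon\Gamma^n\to\{0,1\}$ with $\rk(f_n)>Q^{3k/4}$.
\end{theorem}
\begin{proof}
Let $K=2^{14}-4$, and let $L$ be the language of \cref{lem:refuter}. We use the input lengths $m=Q^{\ell/8}$. Since $n=2^{11}\ell$, we have
\[
m^K=Q^{n-\ell/2}\qquad\text{and}\qquad m^{K-1}=Q^{n-5\ell/8}\,.
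\]
For $z\in\{0,1\}^m$, the formula $\varphi_z$ of \cref{thm:cooklevin} has at most $Q^n$ variables and clauses. We index both by elements of $\Gamma^n$, and let unused clause indices denote the first clause. The circuit $G_z$ has size $O(m^2)=O(Q^{\ell/4})$.

Given a description of $\alpha\colon\Gamma^n\to\F$, let $D_{z,\alpha}$ be the circuit that, on input $x\in\Gamma^n$, checks that clause number $x$ is satisfied by the assignment $[\alpha=1]$. It consists of $G_z$, three circuits for $[\alpha=1]$, and a constant number of further gates. So it has at most $Q^{\ell/3}$ gates and can be built in time $O(Q^{\ell/3})$. It is a tautology if and only if $[\alpha=1]$ satisfies $\varphi_z$.

\paragraph{A fast nondeterministic algorithm.}
The algorithm $\mathcal M$ rejects all inputs whose length is not $Q^{\ell/8}$ for a large enough admissible~$n$. On the other inputs $z$, it guesses descriptions of two functions $\alpha,\tau\colon\Gamma^n\to\F$, and rejects if they are malformed. It computes the bits $[\tau(x)=1]$ for the first $Q^\ell$ points $x$, and runs $\mathcal V$ on $D_{z,\alpha}$ with this string as the transcript. It accepts if $\mathcal V$ does.

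The number of guessed bits is $2Q^{3k}\le Q^{64k}/2=m/2$. The running time is
\[
O\bigl(Q^{\ell/3}+Q^{\ell+3k}+Q^{n-\ell}\bigr)=O(m^{K-1})\,.
\]
If $\mathcal M$ accepts $z$, then $\varphi_z$ is satisfiable, and so $z\in L$. Therefore the string $z$ that \cref{lem:refuter} produces for $\mathcal M$ satisfies
\begin{equation}\label{eq:refuted}
z\in L,\quad\text{and}\quad\mathcal M\text{ rejects $z$ for every guess.}
\end{equation}

\paragraph{The construction.}
To \emph{compress} a function $g\colon\Gamma^U\to\F$, extend it to $n$ coordinates by adding coordinates on which it does not depend, and ask the oracle whether the extension is simple. If it is not, stop the whole procedure and return the extension. If it is, find a description by prefix search, and fix the added coordinates to get a description of~$g$. The procedure is as follows.
\begin{enumerate}
\item Using the oracle, find $z$ satisfying~\eqref{eq:refuted}, and find a satisfying assignment $\alpha\colon\Gamma^n\to\{0,1\}$ of $\varphi_z$.
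\item Compress $\alpha$, and build $D_{z,\alpha}$ from the description obtained.
\item Run $\mathcal V$ on $D_{z,\alpha}$, and answer every request by compressing it.
\item Pad the transcript with zeros to the table of a function $\tau\colon\Gamma^n\to\{0,1\}$, and compress~$\tau$.
\end{enumerate}
Suppose that no compression fails. Then $D_{z,\alpha}$ is a tautology and all answers are correct, so $\mathcal V$ accepts. The descriptions of $\alpha$ and $\tau$ found in steps~2 and~4 then make $\mathcal M$ accept $z$, contrary to~\eqref{eq:refuted}.

Hence the procedure returns a function $g\colon\Gamma^n\to\F$ that is not simple. By~\eqref{eq:indicators}, $\rk([g=\lambda])>Q^{3k/4}$ for some $\lambda\in\F$. We find such a $\lambda$ with $|\F|$ more queries and output $f_n=[g=\lambda]$. All steps take time $Q^{O(n)}$.
\end{proof}

By \cref{thm:hard} and \cref{lem:depth},
\begin{equation}\label{eq:lower}
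P_{f_n,\Pi}\text{ requires circuits over $\F$ of size more than }Q^{cn}
\end{equation}
for \emph{every} partition $\Pi$ into blocks of size at most $k/2$. The two unconditional theorems correspond to two choices of~$\Pi$.

\intromain*
\begin{proof}
Let $\F$ be a finite field onto which $R$ maps. If $\Delta<2^{21}$, then $c\Delta<1$, and the sum of all $t$ variables will do. Otherwise, let $n$ be the largest multiple of $2^{20}\Delta$ with $\Delta Q^{n/\Delta}\le t$. Let $\Pi$ split $[n]$ into $\Delta$ blocks of size $n/\Delta\le k/2$, and let $P_t$ be $P_{f_n,\Pi}$, regarded as a polynomial in $t$ variables. Its coefficients are computed in time $Q^{O(n)}=t^{O(\Delta)}$ with an $\NP$ oracle. By the maximality of $n$, we have $Q^{n/\Delta}>t/(\Delta Q^{2^{20}})$. So the bound in~\eqref{eq:lower} is $\Omega(t^{c\Delta})$, with a hidden constant that depends only on~$\Delta$.
\end{proof}

\introexp*
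\begin{proof}
Let $n$ be the largest admissible integer with $Qn\le t$, and let $\Pi$ consist of singletons. Then $P_{f_n,\Pi}$ is multilinear and has $Qn\le t$ variables. As $Q$ is a constant, $Q^{O(n)}=2^{O(t)}$, and the bound in~\eqref{eq:lower} is $2^{\Omega(t)}$.
\end{proof}

\subsection{Boolean or Arithmetic Lower Bounds}
Let $A$ be the language of all strings $x\in\Gamma^n=\{0,1\}^{bn}$ with $f_n(x)=1$, where $n$ ranges over the large enough admissible integers. By \cref{thm:hard}, $A\in\ENP$. The link to the permanent is the usual one.

\begin{lemma}\label{lem:permanent}
Let $\F$ have odd characteristic. There is an integer constant $a$ with the following property. If $f\colon\Gamma^n\to\{0,1\}$ has a Boolean circuit of size at most $\sigma$, where $\sigma\ge n$, and $\Per_r$ has a circuit over $\F$ of size at most $Q^{cn}$ for some $r\ge\sigma^a$, then $\rk(f)\le Q^{3k/4}$.
\end{lemma}
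\begin{proof}
Let $u$ be variables for the values of the gates. Let $\Phi(x,u)$ be the product of the output value and of one constant-size formula per gate, which checks that gate on Boolean arguments. For $\alpha\in\Gamma$, let $\mathrm{eq}_\alpha$ be the multilinear polynomial that is the indicator of $\alpha$ on $\{0,1\}^b$. If $\Pi$ consists of singletons, then
\[
P_{f,\Pi}=\sum_{x,u\text{ Boolean}}\Phi(x,u)\prod_{j=1}^n\sum_{\alpha\in\Gamma}\mathrm{eq}_\alpha(x_j)\,y_{j,\alpha}\,.
\]
The summand has a formula of size $O(\sigma+n)\le\sigma^2$. Apply \cref{thm:valiant} and \cref{lem:depth}, with any integer $a\ge2a_0$.
\end{proof}

\introalt*
\begin{proof}
If $R=\Z$, take $\F=\F_3$, and otherwise take $\F=R$.

\paragraph{The first alternative.}
Assume that $\ENP\subseteq\Ppoly$. By padding, $\EXP^{\NP}\subseteq\Ppoly$, so $A\in\EXP$ by the first part of \cref{thm:known}. This applies to the language $A$ built over any finite field. The table of $f_n$ is then computable in deterministic time $2^{n^{O(1)}}$, and $n=O(\log t)$ in the proof of \cref{thm:main}. This proves the first claim.

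Next, $f_n$ has Boolean circuits of size $n^e$ for some integer $e\ge1$. Given a large $r$, let $n$ be the largest admissible integer with $n^{ea}\le r$. Since $\rk(f_n)>Q^{3k/4}$, \cref{lem:permanent} shows that $\Per_r$ requires size more than $Q^{cn}=2^{\Omega(r^{1/(ea)})}$.

\paragraph{The second alternative.}
Suppose that both statements fail. Then $\NEXP\subseteq\Ppoly$, and, for every $\delta>0$, $\Per_r$ has circuits over $\F$ of size at most $2^{r^\delta}$ for all large~$r$. By \cref{lem:permanent} and~\eqref{eq:indicators}, the following holds for every constant $e'$ and all large~$n$:
\begin{quote}
$(*)$ a function $g\colon\Gamma^U\to\F$ with $1\le|U|\le n$ is simple if all the functions $[g=\lambda]$ have Boolean circuits of size at most $n^{e'}$.
\end{quote}

Fix $e$, and let $D$ be a tautology with $N$ inputs and at most $N^e$ gates. Add unused inputs so that it has $bn=N+O(1)$ inputs with $n$ admissible. We show that all requests of $\mathcal V$ on $D$ can be answered correctly.

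Consider the following verifier on inputs $(D,j)$, with $j$ written in binary. A witness consists of a table, followed by $j-1$ answers. The verifier runs $\mathcal V$ on $D$. It checks that these are correct answers to the first $j-1$ requests, and that the table is the $j$-th request. This takes exponential time, and the input $(D,j)$ has length $n^{O(1)}$.

Suppose that $j$ is at most the number of requests and that the first $j-1$ requests can be answered correctly. Then $(D,j)$ has a witness. By the second part of \cref{thm:known}, it has a witness encoded by a circuit of size $n^{O(1)}$, where the exponent does not depend on~$j$. The table in this witness is simple by~$(*)$. So the $j-1$ answers in this witness extend to correct answers to the first $j$ requests. By induction on $j$, some transcript makes $\mathcal V$ accept.

Guessing the transcript therefore recognizes such tautologies, for all large $N$, in nondeterministic time $O(Q^{n-\ell})=O(2^{(1-2^{-11})N})$. The third part of \cref{thm:known} gives $\NEXP\not\subseteq\Ppoly$, a contradiction.
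\end{proof}

We prove \cref{cor:recover} in \cref{apx:recover}.

\section{Unbalanced Colorings}\label{sec:coloring}
The multiplication procedure needs to divide a collection of small factors into two classes. An even split would leave half of the summation coordinates shared between the classes. That is slightly too many, so we use a biased split.

\begin{lemma}\label{lem:coloring}
Let $I$ be a set of size $2\ell$ disjoint from $[n]$, and let $(B_e)_{e\in E}$ be a family of subsets of $[n]\cup I$, each of size at most $k$. Suppose that every element of $[n]$ lies in $B_e$ for at most four indices $e$, and every element of $I$ for exactly two. Then the members of the family can be colored red and blue so that
\begin{enumerate}
\item at least $4\ell$ elements of $[n]$ lie in no red set;
\item at least $4\ell$ elements of $[n]$ lie in no blue set;
\item at most $7\ell/8$ elements of $I$ lie both in a red set and in a blue set.
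\end{enumerate}
\end{lemma}
\begin{proof}
Color each $e\in E$ independently, red with probability $1/4$ and blue with probability $3/4$. Let $Y_1,Y_2,Y_3$ be the numbers of elements counted in the three conditions. Then
\[
\mathbb E Y_1\ge(3/4)^4n\ge n/256,\qquad
\mathbb E Y_2\ge(1/4)^4n=n/256,\qquad
\mathbb E Y_3=2\ell\cdot\tfrac38=3\ell/4\,.
\]
Each $Y_j$ is a sum of indicators, one per element. The indicators of two elements are independent unless some $B_e$ contains both, and every covariance is at most $1/4$. An element of $[n]$ shares a set with at most $4k$ elements, and an element of $I$ with at most $2k$, counting the element itself. (An element that lies in no set has a constant indicator.) Hence
\[
\operatorname{Var}Y_1,\ \operatorname{Var}Y_2\le nk,\qquad \operatorname{Var}Y_3\le\ell k\,.
\]
Since $4\ell=n/512$, Chebyshev's inequality gives, for $j\in\{1,2\}$,
\[
\Pr[Y_j<4\ell]\le\frac{nk}{(n/512)^2}=\frac14,\qquad
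\Pr[Y_3>7\ell/8]\le\frac{\ell k}{(\ell/8)^2}=\frac18\,.
\]
These three probabilities sum to less than one.
\end{proof}

\section{Evaluating Circuits on Compressed Truth Tables}\label{sec:evaluation}
In this section, we prove \cref{lem:verifier}.

\subsection{Pair Sums}
\begin{definition}
A set $S\subseteq[n]$ is \emph{short} if $|S|\le n-4\ell$. A \emph{pair sum} for $h\colon\Gamma^n\to\F$ is a representation
\[
h(x)=\sum_j u_j(x_{S_j})\,v_j(x_{T_j})
\]
with at most $Q^\ell$ terms, where all $S_j$ and $T_j$ are short, and all $u_j$ and $v_j$ are listed explicitly. The sets $S_j$ and $T_j$ may overlap.
\end{definition}

For every pair $(S,T)$ of short sets, number the terms with $(S_j,T_j)=(S,T)$ by distinct elements $i\in\Gamma^\ell$, in order of appearance, and fill the unused positions with zero functions. This rewrites the pair sum as
\begin{equation}\label{eq:grouped}
h(x)=\sum_{(S,T)}\ \sum_{i\in\Gamma^\ell}u^{S,T}(i,x_S)\,v^{S,T}(i,x_T)\,.
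\end{equation}
We call the functions $u^{S,T}$ and $v^{S,T}$ the \emph{tables} of the pair sum. Their number depends only on $n$ and is at most $2\cdot4^n$. Each has between $\ell$ and $n-3\ell$ coordinates. All of them can be written down in time $Q^{n-3\ell+k}$.

\subsection{Multiplication}
\begin{lemma}\label{lem:mult}
There is a deterministic algorithm that receives pair sums for $h$ and $h'$, together with an alleged description of each of their tables, and runs in time $Q^{n-3\ell/2}$. If some description is incorrect, it rejects. Otherwise it outputs a pair sum for the pointwise product $hh'$ that has fewer than $Q^\ell$ terms.
\end{lemma}
\begin{proof}
We describe the algorithm in three steps, and then bound its output size and its running time.

\paragraph{Checking.}
Compare every description with its table at every point, and reject if they differ or if the description is malformed.

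\paragraph{Expanding.}
Write $h$ and $h'$ in the form~\eqref{eq:grouped}, with separate summation indices $i$ and $i'$. Let $I$ be the set of the $2\ell$ coordinates of $(i,i')$. The product $hh'$ is a sum of at most $16^n$ expressions
\[
\sum_{(i,i')\in\Gamma^I}u(i,x_S)\,v(i,x_T)\,u'(i',x_{S'})\,v'(i',x_{T'})\,.
\]
Substitute the descriptions for the four tables and multiply out. This writes $hh'$ as a sum of at most $16^nQ^{4k}\le Q^{5k}$ functions of the form
\begin{equation}\label{eq:network}
W(x)=\sum_{(i,i')\in\Gamma^I}\ \prod_{e\in E}g_e\,,
\end{equation}
where the $g_e$ are the factors of four $k$-products, one taken from each description. Thus $|E|\le4n$, and $g_e$ is a function of a set $B_e\subseteq[n]\cup I$ of at most $k$ coordinates.

The factors of a $k$-product partition the coordinates of its table. So every coordinate in $[n]$ lies in at most four of the sets $B_e$. A coordinate of $i$ lies in exactly two, one coming from $u$ and one from $v$. The same holds for $i'$, with $u'$ and $v'$.

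\paragraph{Regrouping.}
For each $W$, find a coloring as in \cref{lem:coloring} by trying all of the at most $16^n$ colorings. Partition $I$ into $I_{\mathrm r}$, $I_{\mathrm b}$, and $I_{\mathrm m}$, according to whether the two factors that contain a coordinate are both red, both blue, or of different colors. No blue factor involves $I_{\mathrm r}$, and no red factor involves $I_{\mathrm b}$. Hence~\eqref{eq:network} equals
\begin{equation}\label{eq:regrouped}
W(x)=\sum_{\mu\in\Gamma^{I_{\mathrm m}}}
\Biggl(\,\sum_{\nu\in\Gamma^{I_{\mathrm r}}}\ \prod_{e\text{ red}}g_e\Biggr)
\Biggl(\,\sum_{\nu'\in\Gamma^{I_{\mathrm b}}}\ \prod_{e\text{ blue}}g_e\Biggr).
\end{equation}
For fixed $\mu$, the first bracket is a function of those coordinates of $x$ that lie in a red set, and the second of those that lie in a blue set. By the first two conditions of \cref{lem:coloring}, both sets of coordinates are short. Compute the two brackets explicitly for every $\mu$ and every $W$, and output all these terms.

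\paragraph{Number of terms.}
By the third condition, \eqref{eq:regrouped} has at most $Q^{7\ell/8}$ terms. The total is at most $Q^{5k+7\ell/8}<Q^\ell$, because $\ell/8=64k$.

\paragraph{Running time.}
Checking involves at most $4\cdot4^n$ tables, with at most $Q^{n-3\ell}$ points each and time $Q^{3k}$ per point. This costs at most $Q^{n-3\ell+4k}$. For one function $W$, the search for a coloring takes time $16^nn^{O(1)}$. To compute a bracket for all $\mu$, we enumerate at most $Q^{n-4\ell}$ values of the relevant coordinates of $x$ and at most $Q^{2\ell}$ values of the coordinates in $I$, and evaluate at most $4n$ factors for each choice. Over all $W$, this costs at most $Q^{n-2\ell+6k}$. Since $\ell/2=256k$, the total time is at most $Q^{n-3\ell/2}$.
\end{proof}

\subsection{The Tautology Test}
\verifier*
\begin{proof}
Convert $D$ into a circuit of NAND gates, which increases its size by at most a constant factor. Regard the value of every node as a function $\Gamma^n\to\{0,1\}\subseteq\F$. To \emph{multiply} two pair sums, $\mathcal V$ requests all their tables one by one, checks each answer on arrival, and applies \cref{lem:mult}.

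\paragraph{Gates.}
An input bit or a constant has a pair sum with one term. Process the gates in topological order. If the inputs of a gate have pair sums for $h$ and $h'$, multiply them, change the sign of every term, and add the term $1\cdot1$. The result has at most $Q^\ell$ terms, so it is a pair sum for $1-hh'$, the value of the gate. In the end we have a pair sum for the function $h$ computed by~$D$.

\paragraph{Inputs.}
Go through the $bn$ input bits. For a bit $\xi$, substitute $\xi=0$ and $\xi=1$ in all factors of the current pair sum. This gives pair sums for $h|_{\xi=0}$ and $h|_{\xi=1}$, regarded as functions on $\Gamma^n$ that do not depend on~$\xi$. Multiply them, and take the product as the new $h$. After the last bit, $h$ is a constant function whose value is the product of the values of $D$ on all inputs. Evaluate it at one point, and accept if the value is~$1$.

\paragraph{Correctness.}
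An incorrect answer causes rejection. If all answers are correct, then by \cref{lem:mult} every pair sum represents exactly the intended function, whichever descriptions were supplied. In that case $\mathcal V$ accepts if and only if $D$ is a tautology.

\paragraph{Complexity.}
There are $O(Q^{\ell/3})+bn\le Q^{\ell/2}$ multiplications. Each makes the same number of requests, which is at most $4\cdot4^n\le Q^k$. So there are at most $Q^{\ell/2+k}\le Q^{\ell-3k}$ requests. Each multiplication, together with the sign changes and substitutions around it, takes time $O(Q^{n-3\ell/2})$. The total time is $O(Q^{n-\ell})$.
\end{proof}

\appendix
\section{Omitted Proofs}\label{sec:apx}

\subsection{Proof of Lemma~\ref{lem:refuter}}\label{apx:refuter}
\refuter*
\begin{proof}
Let $g=\lfloor m/2\rfloor$, and identify $g$-bit strings with the integers from $0$ to $W=2^g-1$. For a program $\mathcal P$ of length at most $\log m$, let $z_w$ be the $m$-bit string that consists of a padded encoding of $\mathcal P$ followed by~$w$. We run $\mathcal P$ with a $g$-bit string of guesses for at most $m^{K-1/2}$ steps, and count an unfinished run as rejecting. Put $z_w$ in $L$ if and only if
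\begin{itemize}
\item $\mathcal P$ rejects $z_0$ with the guess $w$, and
\item either $w=W$, or $\mathcal P$ accepts $z_{w+1}$ with some guess.
\end{itemize}
Strings of any other form are not in $L$. Two simulations suffice to verify membership, so $L\in\NTIME[m^K]$.

Take $\mathcal P=\mathcal M$, and let $m$ be so large that the limits on the program length and on the number of steps have no effect. Each value $\mathcal M(z_w)$ is obtained with one oracle query.

If $\mathcal M(z_0)=0$, then the first condition holds for all $w$, and in particular $z_W\in L$. If $\mathcal M(z_W)=0$, output $z_W$. Otherwise, binary search finds $w<W$ with $\mathcal M(z_w)=0$ and $\mathcal M(z_{w+1})=1$. Then $z_w\in L$, and we output $z_w$.

If $\mathcal M(z_0)=1$, find an accepting guess $w^*$ by prefix search. Then $z_{w^*}\notin L$. If $\mathcal M(z_{w^*})=1$, output $z_{w^*}$. Otherwise, binary search finds $w<w^*$ with $\mathcal M(z_w)=1$ and $\mathcal M(z_{w+1})=0$. Then $z_w\notin L$, and we output $z_w$.
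\end{proof}

\subsection{Proof of Corollary~\ref{cor:recover}}\label{apx:recover}
\introrecover*
\begin{proof}
We use a variant of the polynomial formulation of \problem{MAX-$3$-SAT} from~\cite{BGKMS23}. Take $\F=\F_2$, and suppose that $A$ has Boolean circuits of linear size. Then, for some integer $C\ge1$, the function $f_n$ has a circuit with exactly $Cbn$ gates, some of which may be unused. Given $\gamma>1$, fix $d\ge2^{21}$ with $cd/3>\gamma$, and let $\theta=(C+1)d$. For $n$ a multiple of $2^{20}d$, put $w=bn/d$ and
\[
H_w=\sum_{a_1,\dotsc,a_\theta\in\{0,1\}^w}\ \ \prod_{J\subseteq[\theta],\,|J|=3}z_{J,(a_j)_{j\in J}}\,.
\]
This polynomial has constant degree $\binom\theta3$ and $t=\binom\theta3 2^{3w}$ variables. Its coefficients can be listed in deterministic time polynomial in~$t$.

Let $\Pi$ split $[n]$ into $d$ equal blocks. Read $a_1,\dotsc,a_d$ as the input bits in these blocks, and $a_{d+1},\dotsc,a_\theta$ as the values of the gates. The condition that a gate is computed correctly involves at most three of the strings $a_j$, and so does the condition that the output is~$1$. Assign every condition to one triple $J$ that contains the indices of these strings.

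Substitute $0$ for a variable $z_{J,(a_j)_{j\in J}}$ if its strings violate a condition assigned to~$J$. For every other variable, substitute $y_{j,a_j}$ if $J=\{j,\theta-1,\theta\}$ with $j\le d$, and substitute $1$ otherwise. An input determines the values of all gates, so this projection turns $H_w$ into $P_{f_n,\Pi}$. By~\eqref{eq:lower}, $H_w$ requires circuits of size more than $Q^{cn}=2^{cdw}=\Omega(t^{cd/3})$ over $\F_2$, and hence over~$\Z$. Consecutive values of $w$ differ by a constant, so adding unused variables gives a family with this lower bound for all large~$t$.
\end{proof}

\end{document}
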